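\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newcommand*\RR{\mathbb{R}}
\newcommand*\CC{\mathbb{C}}
\newcommand*\NN{\mathbb{N}}
\newcommand*\Riesz{\mathcal{R}}
\newcommand*\Lapl{\mathscr{L}}
\newcommand*\Test{\mathcal{S}}
\newcommand*\cT{\mathcal{T}}
\newcommand*\dd{\mathrm{d}}
\newcommand*\dil{\mathfrak{d}}
\newcommand*{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Riesz transforms on connected Lie groups]{$L^p$-boundedness of Riesz transforms on arbitrary connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be any left-invariant sub-Laplacian on any connected Lie group $G$, equipped with a right Haar measure. We show that the first-order Riesz transforms of $\Delta$ are bounded on $L^p(G)$ for every $p\in(1,\infty)$. Martini and Plewa had obtained this for a distinguished sub-Laplacian on solvable extensions of Carnot groups, and Liu and Martini for Damek--Ricci spaces. The proof compares $\Delta$ with a sub-Laplacian on a group of polynomial growth, by means of a Wiener--Hopf factorisation and an induction along a chain of normal subgroups. We also show that, on every solvable extension of a Carnot group, the adjoint of the vertical Riesz transform is not of weak type $(1,1)$.
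\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\lie g$. Lebesgue spaces on $G$ always refer to a right Haar measure. Let $X_0,\dots,X_d$ be left-invariant vector fields that generate $\lie g$ as a Lie algebra. The sub-Laplacian
\[
\Delta=-\sum_{j=0}^d X_j^2
\]
is nonnegative and essentially self-adjoint on $L^2(G)$, and the Riesz transforms
\[
\Riesz_j=X_j\Delta^{-1/2},\qquad j=0,\dots,d,
\]
are contractions of $L^2(G)$. If $G$ is compact, we let them vanish on constants. Our main result is the following.

\begin{thm}\label{thm:main}
For every connected Lie group $G$ and every generating system $X_0,\dots,X_d$, the operators $\Riesz_j$ are bounded on $L^p(G)$ for all $p\in(1,\infty)$.
\end{thm}

Since $\Delta^{1/2}=\sum_j\Riesz_j^*X_j$, it follows that
\[
\|\Delta^{1/2}f\|_p\simeq\sum_{j=0}^d\|X_jf\|_p,\qquad f\in C_c^\infty(G),\quad 1<p<\infty.
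\]
The second-order transforms $X_j\Delta^{-1}X_k=-\Riesz_j\Riesz_k^*$ are bounded in the same range.

Two cases of Theorem \ref{thm:main} are classical. Groups of polynomial growth were treated by Alexopoulos \cite{Al}, whose theorem we shall use. On nonamenable groups $\Delta$ has a spectral gap, which makes the problem a local one (cf.\ \cite{Lo}). In addition, the range $p\le2$ is now understood in great generality: after the work of Ouyang, Spector and Stockdale \cite{OSS} on $\RR^n$, Chen, Jiang, Li and Li \cite{CJLL} proved the weak type $(1,1)$ bound on all complete manifolds and on a large class of Dirichlet spaces. No such universal statement holds for $p>2$ \cite{CD}, and the general criteria in that range \cite{ACDH,CDLY} are conditional on gradient estimates. The new content of Theorem \ref{thm:main} is therefore the case where $p>2$ and $G$ is amenable of exponential growth.

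In that case, earlier work has concentrated on one-dimensional extensions of nilpotent groups. The basic example is
\begin{equation}\label{eq:carnot}
G=N\rtimes\RR,\qquad X_0=\partial_u,\qquad \Delta=-\partial_u^2+e^{2u}\Lapl,
\end{equation}
where $N$ is a Carnot group with homogeneous sub-Laplacian $\Lapl$, and $u\in\RR$ acts by dilations. Here the bounds for $p\le 2$ were obtained in \cite{HS,MV} through a nondoubling Calder\'on--Zygmund theory. For $p>2$, Gaudry and Sj\"ogren \cite{GS} dealt with $\Riesz_1$ when $N=\RR$, Martini \cite{Ma} with all the transforms when $N$ is abelian, and Martini and Plewa \cite{MP} with arbitrary $N$. Liu and Martini \cite{LM} then covered the distinguished Laplacian on Damek--Ricci spaces. The last three papers combine operator-valued multiplier theorems with explicit formulas for heat kernels or resolvents.

Theorem \ref{thm:main} contains these $L^p$ bounds and extends them to every other left-invariant sub-Laplacian on the same groups. It also applies, for instance, to Iwasawa $NA$ groups of any rank, to the group Sol, and to solvable groups with complex roots or with a nondiagonalisable action.

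It is asked in \cite{MP,LM} whether the bounds for $p>2$ have an endpoint, in the sense that the adjoints $\Riesz_j^*$ are of weak type $(1,1)$. In the setting \eqref{eq:carnot} with $N$ abelian, this is true for $j>0$ \cite{GS,Ma}, while the case $j=0$ was left open. Liu \cite{Liu} has recently answered the analogous question on homogeneous trees in the negative; see also \cite{BL} for the failure of Hardy space bounds. We show that the answer is negative on Lie groups too, so this endpoint cannot be added to Theorem \ref{thm:main}.

\begin{thm}\label{thm:endpoint}
In the setting \eqref{eq:carnot}, for any nontrivial Carnot group $N$, the operator $\Riesz_0^*$ is not of weak type $(1,1)$.
\end{thm}

Let us describe the proof of Theorem \ref{thm:main}. By transference, we may assume that $G=E\rtimes P$, where $P$ has polynomial growth and $E$ is nilpotent and exponentially distorted. Let $\Delta_P$ be the projection of $\Delta$ to $P$. In view of Alexopoulos' theorem, the main task is to control $\Delta_P^{1/2}$ by $\Delta^{1/2}$ at large scales. Now, $e^{-r^2\Delta}-e^{-r^2\Delta_P}$ is given by a measure that lives at scale $r$ and has zero image in $G/E$. We prove that such a measure, composed with $e^{-R^2\Delta}$, has norm $O((r/R)^\theta)$ on $L^p(G)$ for some $\theta$ \emph{strictly larger than one}, even in a square function sense. This excess makes the comparison summable over scales.

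To obtain this decay we filter $E$ by normal subgroups, in such a way that $G$ acts on each quotient by similarities, of ratio $e^{\alpha}$ say. If $\alpha\neq0$, a translation in that quotient is forgotten by the random walk on $G$ as soon as $\alpha$ has become large along its path. The remaining paths have probability about $r/R$, and a Wiener--Hopf factorisation dominates them by ergodic averages. This gives any exponent below $1$ on every $L^q$, and a $TT^*$ argument gives any exponent below $3/2$ on $L^2$. If $\alpha=0$, we use instead that radial averages over the quotient are central. An iteration on the exponent then combines the different quotients. No explicit formula and no large-time gradient estimate on $G$ is assumed.

Several ingredients are borrowed. The subgroup $E$ is the exponential radical of Guivarc'h \cite{Gu2} and Osin \cite{Os}; for decompositions of the type used here see also \cite{Co}. The factorisation is the classical one of fluctuation theory \cite{Fe}, written on a noncommutative group. Ladder times are a familiar tool on the affine group (see, e.g., \cite{BBE}), and the study of diffusion on solvable groups through the fluctuations of the roots is central to the work of Varopoulos \cite{Va}.

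\subsection*{Structure of the paper}
Section \ref{S:prel} collects background material. In Section \ref{S:riesz} we reduce Theorem \ref{thm:main} to the decay estimate described above, which is proved in Section \ref{S:key}. Section \ref{S:endpoint} is independent of the rest and contains the proof of Theorem \ref{thm:endpoint}. The algebraic and metric facts about amenable groups that we need are proved in an appendix, Section \ref{S:app}.

\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. Constants may depend on the group, on the vector fields and on fixed exponents, but never on the scale parameters $r,s,t,R,\lambda$. The exponent conjugate to $p$ is $p'$, and
\[
\theta_p=1+\min\{1/p,1/p'\}.
\]

\section{Preliminaries}\label{S:prel}

\subsection{Measures and heat kernels}

We identify a finite real Borel measure $\mu$ on $G$ with the operator
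\[
\mu f(g)=\int_G f(gg')\,\dd\mu(g').
\]
Composition corresponds to convolution, which we write as a product. The adjoint $\mu^*$ is the image of $\mu$ under inversion, and $\|\mu\|_{p\to p}$ is at most the total variation $\|\mu\|$. We write $\delta_g$ for a Dirac mass and $I$ for the one at the identity.

A sum of squares of left-invariant vector fields, whether or not they generate $\lie g$, is the generator of a semigroup of symmetric probability measures, and this correspondence commutes with group homomorphisms. We allow the fields to be linearly dependent, since the sum can be rewritten in terms of a basis of their span. We set $h_t=e^{-t\Delta}$ and $h=h_1$.

Let $|g|$ be the Carnot--Carath\'eodory distance of $g$ from the identity. Integration along horizontal curves gives
\begin{equation}\label{eq:poincare}
\|(\delta_g-I)f\|_2\le|g|\,\|\Delta^{1/2}f\|_2 .
\end{equation}
We need two standard consequences of Gaussian bounds \cite{ER,VSC}. First, if $D$ is a left-invariant differential operator and $t>0$, then the operator $Dh_t$ is a finite measure, and for all $c>0$
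\begin{equation}\label{eq:localheat}
\int e^{c|g|}\,\dd|Dh_t|(g)<\infty,\qquad \sup_{0<t\le1}\int e^{c|g|}\,\dd h_t(g)<\infty.
\end{equation}
Second, \emph{on a group of polynomial growth}, for all $t,M>0$,
\begin{equation}\label{eq:polyheat}
\int|g|^M\,\dd h_t(g)\lesssim_M t^{M/2},\qquad \|X_jh_t\|\lesssim t^{-1/2}.
\end{equation}

\subsection{Split groups}

We call $G$ a \emph{split group} if $G=E\rtimes P$, where $E$ is simply connected and nilpotent, $P$ is connected and of polynomial growth, and their Lie algebras $\lie e$ and $\lie p$ have the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} There are $Z\in\lie p$ and $\ad Z$-invariant subspaces $\lie g_+,\lie g_-$ of $\lie e$ which together generate $\lie e$, such that the eigenvalues of $\pm\ad Z$ on $\lie g_\pm$ have positive real part.
\item\label{S2} There are ideals $\lie e=\lie e_0\supset\dots\supset\lie e_l=\{0\}$ of $\lie g$ with $[\lie e,\lie e_i]\subseteq\lie e_{i+1}$, an inner product on $\lie e$, and continuous homomorphisms $\alpha_i:G\to\RR$ vanishing on $E$, such that, in the quotient norm,
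\[
\|\Ad(g)v\|=e^{\alpha_i(g)}\|v\|,\qquad g\in G,\quad v\in\lie e_i/\lie e_{i+1}.
\]
\end{enumerate}
Split groups are amenable. Conversely, every amenable connected Lie group is a quotient of a split group (Proposition \ref{prop:cover}).

\subsection{Square function estimates}

For a set $\cT$ of operators, let $[\cT]_p$ be the best constant in
\[
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_p\le[\cT]_p\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\]
for finite sequences $T_k\in\cT$ and $f_k\in L^p(G)$. The sums may be replaced by integrals. This quantity is subadditive and submultiplicative, and is not increased by taking averages. It is also not increased if positive measures $\nu$ are replaced by measures $\mu$ with $|\mu|\le\nu$. Moreover $[\cT^*]_p=[\cT]_{p'}$ and $[\cT]_2=\sup_{T\in\cT}\|T\|_{2\to2}$, and by interpolation
\begin{equation}\label{eq:interp}
[\cT]_p\le[\cT]_2^{\vartheta}\,[\cT]_q^{1-\vartheta},\qquad \frac1p=\frac\vartheta2+\frac{1-\vartheta}q,\quad 0\le\vartheta\le1.
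\end{equation}
We call $\cT$ \emph{tame} if $[\cT]_q<\infty$ for all $q\in(1,\infty)$.

Let $e^{-tL}$ be a symmetric Markov semigroup and $1<p<\infty$. By Stein's theory \cite{St}, its maximal operator is bounded on $L^p$, one has $\|L^ae^{-tL}\|_{p\to p}\lesssim_a t^{-a}$ for $a>0$, and
\begin{equation}\label{eq:gfunction}
\Big\|\Big(\int_0^\infty|tLe^{-tL}f|^2\,\frac{\dd t}t\Big)^{1/2}\Big\|_p\lesssim\|f\|_p.
\end{equation}
Furthermore, $\|L^{iu}\|_{p\to p}\lesssim e^{\omega|u|}$ for some $\omega=\omega(p)<\pi/2$ \cite{Cow}. The next lemma is well known.

\begin{lm}\label{lm:tame}
The sets $\{e^{-tL}\}_{t>0}$ and $\{tLe^{-tL}\}_{t>0}$ are tame. For any subprobability measure $\Lambda$ on $G$, so is the set of averages $n^{-1}\sum_{j=0}^{n-1}\Lambda^j$, $n\ge1$.
\end{lm}
\begin{proof}
If the $T_k$ are taken from the first or the third set, then $|T_kf|^2\le T_k|f|^2$. Hence, for $w\ge0$,
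\[
\int\sum_k|T_kf_k|^2\,w\le\int\sum_k|f_k|^2\,\sup_kT_k^*w .
\]
Stein's maximal theorem, or the maximal ergodic theorem \cite[VIII.6]{DS}, gives the claim for $q>2$. Both apply to the adjoints as well, so $q<2$ follows by duality. For the second set, use the formula $tLe^{-tL}=\frac1{2\pi}\int_\RR\Gamma(1-iu)\,t^{iu}L^{iu}\,\dd u$.
\end{proof}

We shall meet families of operators $T=T(r,\lambda)$ with parameters $r,\lambda\ge1$. For such a family we abbreviate
\[
[T]_p=[\{T(r,\lambda):r\ge1\}]_p,
\]
which is a function of $\lambda$. The family is tame if the set of all its members is. It is \emph{negligible} if $[T]_q\lesssim_{q,M}\lambda^{-M}$ for all $q\in(1,\infty)$ and all $M$. By \eqref{eq:interp}, a tame family with $\|T\|_{2\to2}\lesssim_M\lambda^{-M}$ for all $M$ is negligible.

\section{Riesz transforms}\label{S:riesz}

From now on $p\in(1,\infty)$ is fixed.

\subsection{Reduction to split groups}

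Let $\Test$ be the space of smooth functions on $G$ whose left-invariant derivatives of all orders $k\geq0$ lie in $L^1\cap L^\infty$. For $\varepsilon>0$ consider the finite measures
\[
\Riesz_j^\varepsilon=X_jh_\varepsilon(\varepsilon+\Delta)^{-1/2}.
\]
They converge strongly on $L^2$ to $\Riesz_j$ as $\varepsilon\to0$. The operator $h_\varepsilon$ maps $L^1\cap L^\infty$ into $\Test$, and the binomial series for $(I-\varepsilon(\varepsilon+\Delta)^{-1})^{1/2}$ shows that $\|\Delta^{1/2}(\varepsilon+\Delta)^{-1/2}\|_{p\to p}\le2$. Thus the $L^p$-boundedness of the $\Riesz_j$, the uniform $L^p$-boundedness of the $\Riesz_j^\varepsilon$, and the inequality
\begin{equation}\label{eq:Rp}
\|X_jf\|_p\lesssim\|\Delta^{1/2}f\|_p,\qquad f\in\Test,\quad j=0,\dots,d,
\end{equation}
are all equivalent. We rely on the following known results.

\begin{thm}\label{thm:known}
\begin{enumerate}[label=(\roman*)]
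\item\label{known:local} \textup{(\cite{BER}; see also \cite{PV})} On any connected Lie group,
\[
\|X_jf\|_p\lesssim\|f\|_p+\|\Delta^{1/2}f\|_p,\qquad f\in\Test.
\]
\item\label{known:poly} \textup{(\cite{Al})} On a connected Lie group of polynomial growth, \eqref{eq:Rp} holds for every generating system.
\end{enumerate}
\end{thm}

Notice that \eqref{eq:Rp} also makes sense for systems that do not generate $\lie g$.

\begin{lm}\label{lm:transf}
Let $\phi:\tilde G\to G$ be a homomorphism of connected Lie groups, with $\tilde G$ amenable. If \eqref{eq:Rp} holds on $\tilde G$ for a generating system $(\tilde X_j)$, then it holds on $G$ for the system $X_j=\dd\phi(\tilde X_j)$.
\end{lm}
\begin{proof}
By the transference theorem \cite[Theorem 2.4]{CW}, the image under $\phi$ of an absolutely continuous finite measure $\mu$ has norm on $L^p(G)$ at most that of $\mu$ on $L^p(\tilde G)$. So the operators $X_jh_\varepsilon(\varepsilon+\Delta)^{-1/2}$ are uniformly bounded on $L^p(G)$, and
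\[
\|X_jh_\varepsilon f\|_p\lesssim\|(\varepsilon+\Delta)^{1/2}f\|_p\le\|\Delta^{1/2}f\|_p+\sqrt\varepsilon\,\|f\|_p .
\]
The last step follows from $L^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(I-e^{-tL})\,t^{-3/2}\,\dd t$. Since $X_jh_\varepsilon f\to X_jf$ as distributions, we conclude by letting $\varepsilon\to0$.
\end{proof}

\begin{prop}\label{prop:reduction}
If \eqref{eq:Rp} holds for all generating systems on all split groups with $E$ nontrivial, then it holds for all generating systems on all connected Lie groups.
\end{prop}
\begin{proof}
Suppose that $G$ is not amenable. Then its regular representation has no almost invariant vectors \cite{Pa}, so $\Delta$ has a spectral gap by \eqref{eq:poincare}. By interpolation, $\|h_t\|_{p\to p}$ decays exponentially. Hence $\Delta^{-1/2}$ is bounded on $L^p$, and Theorem \ref{thm:known}\ref{known:local} gives \eqref{eq:Rp}.

If $G$ is amenable, Proposition \ref{prop:cover} provides a surjective homomorphism $\phi:\tilde G\to G$ with $\tilde G$ split. Lift the $X_j$ to $\tilde G$ and append a basis of $\ker\dd\phi$. This is a generating system on $\tilde G$. It satisfies \eqref{eq:Rp}, by assumption or, if $E$ is trivial, by Theorem \ref{thm:known}\ref{known:poly}. Now apply Lemma \ref{lm:transf}.
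\end{proof}

\subsection{Averages over normal subgroups}

Until the end of Section \ref{S:key}, $G=E\rtimes P$ is a split group with $E$ nontrivial. In particular $G$ is noncompact and $\Delta$ is injective on $L^2(G)$.

The components $X_j^P\in\lie p$ of the $X_j$ generate $\lie p$. We put $\Delta_P=-\sum_j(X_j^P)^2$ and regard $h_t^P=e^{-t\Delta_P}$ as a measure on $G$ carried by $P$.

Let $E_i=\exp\lie e_i$, a closed normal subgroup of $G$, and let $\Pi_i\mu$ be the image in $G/E_i$ of a measure $\mu$. The map $\Pi_i$ is multiplicative, and $\Pi_0h_t=\Pi_0h_t^P$. Let $L_i=-\sum_kY_k^2$, where $(Y_k)$ is an orthonormal basis of $\lie e_i$. For $r\ge1$ define
\[
S_r^i=\exp(-e^{2r}L_i),\qquad Q_r^i=I-S_r^i .
\]
Then $S^i_r$ is a symmetric probability measure on $E_i$, so $\Pi_iQ_r^i=0$; also $Q^l_r=0$. Finally, for $s\ge1$ we introduce the symmetric probability measures
\begin{equation}\label{eq:J}
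J_s=s^{-2}\sum_{k\ge0}(1-s^{-2})^k\,h_{k+1}=\big(I+s^2(e^{\Delta}-I)\big)^{-1}.
\end{equation}
They satisfy the resolvent identity
\begin{equation}\label{eq:resolvent}
(I-J_s)J_R=(s/R)^2J_s(I-J_R).
\end{equation}
By Lemma \ref{lm:tame}, the $h_t$, $h_t^P$, $S^i_r$, $Q_r^i$ and $J_s$ form tame sets.

We say that a family of measures $\mu$ \emph{has scale $s$}, where $s\ge1$ may depend on the parameters of the family, if
\[
\int(1+|g|/s)^M\,\dd|\mu|(g)\lesssim_M1\qquad\text{for all }M>0,
\]
uniformly in the parameters. This property is preserved under finite sums, products, domination, and enlargement of $s$. By Lemma \ref{lm:scale} in the appendix,
\begin{equation}\label{eq:scales}
h_{s^2},\quad h^P_{s^2},\quad J_s,\quad S_s^i,\quad Q_s^i\qquad\text{have scale }s .
\end{equation}
The next lemma allows us to lift estimates from $G/E_i$ to $G$.

\begin{lm}\label{lm:lift}
If $\mu$ has scale $s$, then for all $K\ge1$ and $M>0$,
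\[
\|\mu S^i_{Ks}\|\le\|\Pi_i\mu\|+C_MK^{-M}.
\]
In particular, if $\mu=\mu(r,\lambda)$ is also tame and $\|\Pi_i\mu\|\lesssim_M\lambda^{-M}$ for all $M$, then $\mu S^i_{\lambda^\kappa s}$ is negligible for every $\kappa>0$.
\end{lm}
\begin{proof}
For $g=\exp(Y)y$, with $Y\in\lie e$ and $y\in P$, put $\varsigma(g)=\exp(Y')y$, where $Y'$ is the component of $Y$ orthogonal to $\lie e_i$. Then $\varsigma(g)$ depends only on the coset $gE_i$, and $g=\varsigma(g)x(g)$ with $x(g)\in E_i$. Let $|\cdot|_{E_i}$ be the Riemannian distance from the identity in $E_i$. By Lemma \ref{lm:metric} and \eqref{eq:nilp}, we have $|\varsigma(g)|\lesssim1+|g|$. Therefore $|x(g)|\lesssim1+|g|$, and $|x(g)|_{E_i}\le Ce^{C|g|}$.

By \eqref{eq:polyheat} on $E_i$, we have $\|(\delta_x-I)S^i_{Ks}\|\lesssim e^{-Ks}|x|_{E_i}$ for $x\in E_i$. Now
\[
\mu S^i_{Ks}=\Big(\int\delta_{\varsigma(g)}\,\dd\mu(g)\Big)S^i_{Ks}+\int\delta_{\varsigma(g)}(\delta_{x(g)}-I)S^i_{Ks}\,\dd\mu(g).
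\]
The measure in parentheses is an image of $\Pi_i\mu$, so the first term has norm at most $\|\Pi_i\mu\|$. The second has norm at most
\[
Ce^{-Ks/2}\|\mu\|+2|\mu|\{g:2C|g|>Ks\}\lesssim_MK^{-M}.\qedhere
\]
\end{proof}

We can now state the main estimate, whose proof occupies Section \ref{S:key}.

\begin{thm}\label{thm:key}
For $i=0,\dots,l$ and all $\theta<\theta_p$,
\[
[Q_r^iJ_{\lambda r}]_p\lesssim\lambda^{-\theta},\qquad\lambda\ge1 .
\]
\end{thm}

\begin{cor}\label{cor:key}
Let $(\nu_r)_{r\ge1}$ be a tame family of measures of scale $r$ with $\Pi_0\nu_r=0$. Then $[\nu_rh_{1+\lambda^2r^2}]_p\lesssim\lambda^{-\theta}$ for all $\theta<\theta_p$.
\end{cor}
\begin{proof}
Let $R=\lambda r$. By \eqref{eq:J},
\[
h_{1+R^2}=J_R\Big(h_{1+R^2}+R^2\int_0^1\Delta h_{R^2+u}\,\dd u\Big),
\]
and the second factor is tame by Lemma \ref{lm:tame}. For $\kappa\in(0,1)$ write
\[
\nu_rJ_R=\nu_rQ^0_{\lambda^\kappa r}J_R+\nu_rS^0_{\lambda^\kappa r}J_R .
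\]
The last term is negligible by Lemma \ref{lm:lift}. By Theorem \ref{thm:key}, the first has $[\,\cdot\,]_p\lesssim\lambda^{-(1-\kappa)\theta}$ for all $\theta<\theta_p$. As $\kappa$ is arbitrary, the claim follows.
\end{proof}

\subsection{Comparison with the sub-Laplacian on $P$}

\begin{prop}\label{prop:comparison}
Theorem \ref{thm:key} implies that \eqref{eq:Rp} holds on $G$.
\end{prop}
\begin{proof}
Fix $\theta\in(1,\theta_p)$. Let $f\in\Test$, $F=\Delta^{1/2}f$ and $f_1=hf$. The local part $f-f_1=\int_0^1\Delta^{1/2}h_tF\,\dd t$ has $L^p$-norm $\lesssim\|F\|_p$, and so does $\Delta^{1/2}(f-f_1)=(I-h)F$. By Theorem \ref{thm:known}\ref{known:local}, it only remains to estimate $X_jf_1$.

Let $D$ be a left-invariant differential operator that annihilates the smooth functions lifted from $G/E$. By \eqref{eq:localheat}, the measure $Dh$ has scale $1$; moreover $\Pi_0(Dh)=0$. Corollary \ref{cor:key}, applied to the constant family $Dh$, gives $\|Dh\,h_t\|_{p\to p}\lesssim(1+t)^{-\theta/2}$. Since $f=\int_0^\infty h_tF\,(\pi t)^{-1/2}\,\dd t$ and $\theta>1$, we obtain
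\[
\|Df_1\|_p\lesssim\|F\|_p .
\]
We apply this to $D=X_j-X_j^P$ and to $D=\Delta-\Delta_P$. As $\Delta f_1=\Delta^{1/2}hF$, we get
\begin{equation}\label{eq:twoD}
\|(X_j-X_j^P)f_1\|_p+\|\Delta_Pf_1\|_p\lesssim\|F\|_p .
\end{equation}
Theorem \ref{thm:known}\ref{known:poly} and Lemma \ref{lm:transf}, for the inclusion $P\to G$, show that $\|X_j^Pf_1\|_p\lesssim\|\Delta_P^{1/2}f_1\|_p$. We are thus reduced to proving that $\|\Delta_P^{1/2}f_1\|_p\lesssim\|F\|_p$.

Let $\varphi\in L^2\cap L^{p'}$ with $\|\varphi\|_{p'}=1$. By the spectral theorem,
\[
\langle\Delta_P^{1/2}f_1,\varphi\rangle=c\int_0^\infty\big\langle t^{-1/2}(I-h_t^P)f_1,\;t\Delta_Ph_t^P\varphi\big\rangle\,\frac{\dd t}t .
\]
The part $t\le1$ is controlled by \eqref{eq:twoD}, because $\|(I-h_t^P)f_1\|_p\le t\|\Delta_Pf_1\|_p$. For $t\ge1$, by the Cauchy--Schwarz inequality and \eqref{eq:gfunction} for $\Delta_P$, it is enough to show that
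\begin{equation}\label{eq:square}
\Big\|\Big(\int_1^\infty|t^{-1/2}(I-h_t^P)f_1|^2\,\frac{\dd t}t\Big)^{1/2}\Big\|_p\lesssim\|F\|_p .
\end{equation}

Put $F_s=s\Delta h_sF$. Then $f=c\int_0^\infty\sqrt s\,h_sF_s\,\dd s/s$, for another constant $c$, and the substitution $s=\lambda^2t$ gives
\[
t^{-1/2}(I-h_t^P)f_1=2c\int_0^\infty(I-h_t^P)\,h_{1+\lambda^2t}\,F_{\lambda^2t}\,\dd\lambda .
\]
By Minkowski's inequality and \eqref{eq:gfunction} for $\Delta$, the left-hand side of \eqref{eq:square} is
\[
\lesssim\|F\|_p\int_0^\infty\big[\{(I-h_t^P)h_{1+\lambda^2t}:t\ge1\}\big]_p\,\dd\lambda .
\]
The integrand is bounded, by tameness. For $\lambda\ge1$ we write
\[
(I-h_t^P)h_{1+\lambda^2t}=\int_0^t\Delta h_{1+\lambda^2t+u}\,\dd u+(h_t-h_t^P)h_{1+\lambda^2t}.
\]
The first term contributes $O(\lambda^{-2})$ by Lemma \ref{lm:tame}. The second contributes $O(\lambda^{-\theta})$ by Corollary \ref{cor:key} with $\nu_r=h_{r^2}-h_{r^2}^P$. So the integral in $\lambda$ converges.
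\end{proof}

\section{Estimates for the averages}\label{S:key}

In this section we prove Theorem \ref{thm:key}. We first treat a single quotient $E_i/E_{i+1}$ and then argue by downward induction on $i$.

\subsection{A Wiener--Hopf factorisation}

Let $\alpha:G\to\RR$ be a nontrivial continuous homomorphism. As the $X_j$ generate $\lie g$, the numbers $\dd\alpha(X_j)$ are not all zero. The image of $h_t$ under $\alpha$ is therefore a centred Gaussian of variance $ct$, with $c>0$.

\begin{lm}\label{lm:WH}
There are subprobability measures $\Lambda$ and $\Lambda_s\le\Lambda$, $s\ge1$, concentrated on $\{\alpha>0\}$, such that the
\[
W_s=s^{-1}\sum_{j\ge0}\Lambda_s^j
\]
form a tame set of probability measures, and $J_s=W_sW_s^*h$.
\end{lm}
\begin{proof}
Let $g_1,g_2,\dots$ be independent with law $h$, and let $b_k=\alpha(g_1\cdots g_k)$, with $b_0=0$. Almost surely the $b_k$ are distinct. Call $k\ge0$ a ladder time if $b_k>b_j$ for all $j<k$. Restrict the law of $g_1\cdots g_k$ to the event that $k$ is a ladder time, and call the result $u_k$. Restrict it to the event that $k$ is the first positive ladder time, and call the result $v_k$. With $z=1-s^{-2}$, set
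\[
\Lambda_s=\sum_{k\ge1}z^kv_k,\qquad \Lambda=\sum_{k\ge1}v_k .
\]
Cutting a path at its ladder times gives $\sum_kz^ku_k=\sum_j\Lambda_s^j=sW_s$.

The map $(g_1,\dots,g_k)\mapsto(g_k^{-1},\dots,g_1^{-1})$ preserves the joint law, inverts the product, and replaces $b_j$ by $b_{k-j}-b_k$. Hence $u_k^*$ is the law of $g_1\cdots g_k$ restricted to $\{b_1,\dots,b_k<0\}$. Cutting a path of length $n$ at the time when $b$ is maximal, we find that $h_n=\sum_{k=0}^nu_ku_{n-k}^*$. Therefore $\sum_nz^nh_n=s^2W_sW_s^*$, which gives $J_s=W_sW_s^*h$. Comparing total masses, we see that $\|W_s\|=1$ and $\|\Lambda_s\|=1-1/s$.

Let $A_n=n^{-1}\sum_{j<n}\Lambda^j$ and, for $k\geq0$, let $W_{s,k}=s^{-1}\sum_{ks\le j<(k+1)s}\Lambda_s^j$. Then
\[
\|W_{s,k}\|\le2e^{-k},\qquad W_{s,k}\le(k+2)A_{\lceil(k+1)s\rceil}.
\]
By Lemma \ref{lm:tame} and \eqref{eq:interp}, for each $q\in(1,\infty)$ there is $c_q>0$ such that $[\{W_{s,k}:s\ge1\}]_q\lesssim(k+2)e^{-c_qk}$. Summing over $k$ proves tameness.
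\end{proof}

\subsection{A single quotient}

\begin{prop}\label{prop:step}
For each $i\in\{0,\dots,l-1\}$ there is an integer $m\ge1$ such that, for all $\kappa>0$ and $\theta<\theta_p$,
\[
\big[Q_r^i\,J_{\lambda r}^m\,S^{i+1}_{\lambda^{1+\kappa}r}\big]_p\lesssim\lambda^{-\theta}.
\]
\end{prop}
\begin{proof}
We abbreviate
\[
s=\lambda r,\quad Q=Q_r^i,\quad S=S^{i+1}_{\lambda^\kappa s},\quad T=QJ_s^mS,\quad \Pi=\Pi_{i+1},\quad\alpha=\alpha_i .
\]
By \ref{S2}, $\alpha$ is also defined on $G/E_{i+1}$, and $V=E_i/E_{i+1}$ is an abelian normal subgroup of $G/E_{i+1}$. We identify $V$ with the Euclidean space $\lie e_i/\lie e_{i+1}$. Then $\Pi S_r^i$ is the Euclidean heat kernel on $V$ at time $e^{2r}$.

\smallskip
\emph{The case $\alpha=0$.} Put $Q'=Q^i_{\sqrt\lambda\,r}$. By \eqref{eq:J} we have $\|\Delta^{1/2}J_s\|_{2\to2}\le1/s$. So \eqref{eq:poincare} and \eqref{eq:scales} give $\|Q'J_s\|_{2\to2}\lesssim\lambda^{-1/2}$. By tameness and \eqref{eq:interp}, we can choose $m$, depending only on $p$, such that
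\[
[(Q'J_s)^m]_p\lesssim\lambda^{-2}.
\]
Now
\[
T=Q(I-Q'^m)J_s^mS+Q\big(Q'^mJ_s^m-(Q'J_s)^m\big)S+Q(Q'J_s)^mS .
\]
The first term is negligible by Lemma \ref{lm:lift}, since $Q(I-Q'^m)=QS^i_{\sqrt\lambda\,r}\sum_{k<m}Q'^k$ and $\Pi_iQ=0$. As $G$ acts on $V$ by orthogonal maps, $\Pi Q'$ is invariant under conjugation, so it commutes with all measures on $G/E_{i+1}$. Thus $Q'^mJ_s^m-(Q'J_s)^m$, which is tame and has scale $s$, is annihilated by $\Pi$. The second term is then negligible too, and $[T]_p\lesssim\lambda^{-2}$.

\smallskip
\emph{The case $\alpha\ne0$.} We take $m=2$. We first claim that, for $b\in\{0,1\}$ and $g\in G$,
\begin{equation}\label{eq:absorb}
\int e^{b\alpha}\,\dd|\Pi(Q\delta_gh)|\lesssim e^{r+(b-1)\alpha(g)}.
\end{equation}
Indeed, given $v\in V$, lift $\Ad(g^{-1})v$ to a vector $Y\in\lie e_i$ of norm $e^{-\alpha(g)}\|v\|$. Then
\[
(\delta_v-I)\Pi(\delta_gh)=\Pi\big(\delta_g(\delta_{\exp Y}-I)h\big)=\int_0^1\Pi\big(\delta_{g\exp(tY)}\,Yh\big)\,\dd t .
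\]
Since $\alpha$ vanishes on $E$, \eqref{eq:localheat} shows that the variation of this measure, with weight $e^{b\alpha}$, is $\lesssim e^{b\alpha(g)}\|Y\|$. Integrating in $v$ against $\Pi S_r^i$ gives \eqref{eq:absorb}.

We now use Lemma \ref{lm:WH} and the averages $A_n$ from its proof. As $\Lambda$ is concentrated on $\{\alpha>0\}$, the number $\gamma=\int e^{-\alpha}\,\dd\Lambda$ is less than $1$. Choose $C_0>0$ with $\gamma^{C_0}\le e^{-2}$, fix $\varepsilon\in(0,1)$, and let $n=\lceil C_0\lambda^\varepsilon r\rceil$. Then
\begin{equation}\label{eq:split}
J_s=B+\Lambda_s^nJ_s,\qquad 0\le B=s^{-1}\sum_{j<n}\Lambda_s^j\,W_s^*h\le\frac ns\,A_nW_s^*h .
\end{equation}
Consequently, for every $q\in(1,\infty)$,
\begin{equation}\label{eq:B}
\|B\|+[B]_q\lesssim\lambda^{\varepsilon-1}.
\end{equation}
On the other hand, $J_s$ is the product of $h$ and a probability measure commuting with $h$. So \eqref{eq:absorb} with $b=0$ yields
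\begin{equation}\label{eq:good}
\|\Pi(Q\Lambda_s^nJ_s)\|\lesssim e^r\int e^{-\alpha}\,\dd\Lambda^n=e^r\gamma^n\le e^{-\lambda^\varepsilon}.
\end{equation}
Since $0\le\Lambda_s^nJ_s\le J_s$, the family $Q\Lambda_s^nJ_s^2$ is tame and has scale $s$. By \eqref{eq:good} and Lemma \ref{lm:lift}, $T-QBJ_sS=Q\Lambda_s^nJ_s^2S$ is negligible. Together with \eqref{eq:B}, this proves that
\begin{equation}\label{eq:Tq}
[T]_q\lesssim\lambda^{-(1-\varepsilon)},\qquad1<q<\infty .
\end{equation}

Next we improve this bound for $q=2$. Let $U=QJ_s^2$, and consider the symmetric measure
\[
\mu=\Pi(UU^*)=\Pi(QJ_s)\;\Pi(J_s^2)\;\Pi(QJ_s)^*.
\]
By \eqref{eq:split}--\eqref{eq:good}, the two outer factors have total variation $\lesssim\lambda^{\varepsilon-1}$. The image of $J_s$ under $\alpha$ has density
\[
\lesssim s^{-2}\sum_{k\ge0}(1-s^{-2})^k(k+1)^{-1/2}\lesssim s^{-1}.
\]
Hence the image of $|\mu|$ under $\alpha$ has density $\lesssim\lambda^{2\varepsilon-2}/s$. Moreover, $\mu$ is an average in $g$ of the measures $\Pi(Q\delta_gh)\,\Pi Q$, and $\Pi Q$ is carried by $\ker\alpha$. So \eqref{eq:absorb} with $b=1$ gives $\int e^\alpha\,\dd|\mu|\lesssim e^r$. By symmetry, the same bound holds with $e^{-\alpha}$ in place of $e^\alpha$. Taking $a=2\lambda^\varepsilon r$, we conclude that
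\[
\|\mu\|=|\mu|\{|\alpha|\le a\}+|\mu|\{|\alpha|>a\}\lesssim\lambda^{2\varepsilon-2}\,\frac as+e^{r-a}\lesssim\lambda^{3\varepsilon-3}.
\]

To return to $G$, put $S'=S^{i+1}_{\lambda^{\kappa/2}s}$. By Lemma \ref{lm:lift},
\[
\|S'U\|_{2\to2}^2=\|S'UU^*S'\|_{2\to2}\le\|UU^*S'\|\lesssim\lambda^{3\varepsilon-3}.
\]
The tame family $(I-S')U$ has scale $\lambda^{\kappa/2}s$ and is annihilated by $\Pi$. So $(I-S')US$ is negligible, by the same lemma. As $T=S'US+(I-S')US$, we obtain
\begin{equation}\label{eq:T2}
[T]_2\lesssim\lambda^{-3(1-\varepsilon)/2}.
\end{equation}

Finally, \eqref{eq:interp}, \eqref{eq:Tq} and \eqref{eq:T2} give $[T]_p\lesssim\lambda^{-(1-\varepsilon)(1+\vartheta/2)}$. If $p=2$ we take $\vartheta=1$. Otherwise we let $q\to\infty$ or $q\to1$, according as $p>2$ or $p<2$, so that $1+\vartheta/2\to\theta_p$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

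\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Call $\sigma\in[0,\theta_p]$ \emph{admissible for $i$} if $[Q_r^iJ_{\lambda r}]_p\lesssim\lambda^{-\sigma}$. By tameness, $0$ is admissible. Let $\sigma_i$ be the supremum of the admissible exponents. We must show that $\sigma_i=\theta_p$. This is clear for $i=l$, as $Q^l_r=0$.

Suppose that $\sigma_{i+1}=\theta_p$ but $\sigma_i<\theta_p$. Choose $\eta\in(0,1)$ with $(1-\eta)\theta_p>\sigma_i$. Let $\sigma$ be admissible for $i$, let $0<\theta<\theta_p$, and let $0<\kappa<(1-\eta)/2$. With $m$ as in Proposition \ref{prop:step}, put
\[
s=\lambda^\eta r,\quad s_1=\lambda^\kappa s,\quad s_2=\lambda^\kappa s_1,\quad R=\lambda r,\qquad T=Q_r^iJ_s^mS^{i+1}_{s_1}.
\]
That proposition, with $\lambda^\eta$ and $\kappa/\eta$ in place of $\lambda$ and $\kappa$, gives $[T]_p\lesssim\lambda^{-\eta\theta}$. We decompose
\[
Q_r^iJ_R=Q_r^i(I-J_s^m)J_R+Q_r^iJ_s^m\,Q^{i+1}_{s_1}J_R+T\,Q^i_{s_2}J_R+TS^i_{s_2}J_R
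\]
and estimate $[\,\cdot\,]_p$ for each term. The first is $O(\lambda^{-2(1-\eta)})$, by \eqref{eq:resolvent}. The second is $O(\lambda^{-(1-\eta-\kappa)\theta})$, because $\theta$ is admissible for $i+1$. The third is $O(\lambda^{-\eta\theta-(1-\eta-2\kappa)\sigma})$, because $\sigma$ is admissible for $i$. The fourth is negligible by Lemma \ref{lm:lift}, because $T$ is tame, has scale $s_1$, and satisfies $\Pi_iT=0$.

The smallest of these three exponents is thus admissible for $i$. Letting $\kappa\to0$, $\theta\to\theta_p$ and $\sigma\to\sigma_i$, and recalling that $\theta_p<2$, we get
\[
\sigma_i\ge\min\{(1-\eta)\theta_p,\ \eta\theta_p+(1-\eta)\sigma_i\}>\sigma_i,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:key} and Proposition \ref{prop:comparison}, the inequality \eqref{eq:Rp} holds for all $p\in(1,\infty)$ and all generating systems on split groups with $E$ nontrivial. Proposition \ref{prop:reduction} extends it to all connected Lie groups.
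\end{proof}

\section{Failure of the endpoint bound for the adjoint}\label{S:endpoint}

Here $G$ and $\Delta$ are as in \eqref{eq:carnot}, with right Haar measure $\dd x\,\dd u$. We write $\dil_t$ for the dilations of $N$, $Q$ for its homogeneous dimension, and $|\cdot|_N$ for its Carnot--Carath\'eodory norm. Since $\Riesz_0$ is of weak type $(1,1)$ \cite{MV}, it is enough to show that
\[
T=\Riesz_0-\Riesz_0^*
\]
is not. The idea of studying this difference is taken from \cite{MP}.

\begin{lm}\label{lm:kernel}
There are probability densities $k_w$ on $N$, $|w|\ge1$, with
\[
\inf_{|w|\ge1}\inf_{|y|_N\le1}k_w(y)>0,\qquad\eta(K):=\sup_{|w|\ge1}\int_{|y|_N>K}k_w(y)\,\dd y\xrightarrow[K\to\infty]{}0,
\]
such that the following holds. If $f$ is bounded and compactly supported, then
\begin{equation}\label{eq:Tkernel}
Tf(x,u)=\frac2\pi\int_\RR\int_Nf\big(x\,\dil_{e^{\max(u,v)}}y,\,v\big)\,k_{v-u}(y)\,\dd y\,\frac{\dd v}{v-u}
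\end{equation}
for almost all $(x,u)$ such that $f(\cdot,v)=0$ whenever $|v-u|<1$.
\end{lm}
\begin{proof}
By \cite[Theorem 2.1]{Gn} (see also \cite[Sections 2 and 3]{MP}), there are continuous functions $\psi_t$, with $|\psi_t(\zeta)|\lesssim_t\zeta^{-2}$, such that
\[
e^{-t\Delta}f(\cdot,u)=\int_\RR\int_0^\infty\psi_t(\zeta)\,e^{-\cosh(u-v)/\zeta}\,e^{-\zeta e^{u+v}\Lapl/2}f(\cdot,v)\,\dd\zeta\,\dd v .
\]
The same formula holds when $\Lapl$ is replaced by a positive scalar. By the Feynman--Kac formula, the resulting kernel is, as a function of that scalar, the Laplace transform of a positive measure. Hence $\psi_t\ge0$. Letting the scalar tend to $0$ gives
\[
\int_0^\infty\psi_t(\zeta)\,e^{-\cosh w/\zeta}\,\dd\zeta=(4\pi t)^{-1/2}e^{-w^2/4t}.
\]
Set $\Psi(\zeta)=\zeta^{-1}\int_0^\infty\psi_t(\zeta)(\pi t)^{-1/2}\,\dd t$. Differentiating in $w$ and integrating in $t$, we obtain
\[
\Phi(\cosh w):=\int_0^\infty\Psi(\zeta)\,e^{-\cosh w/\zeta}\,\dd\zeta=\frac1{\pi w\sinh w}.
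\]
Let $m_w$ be the probability measure $\Psi(\zeta)e^{-\cosh w/\zeta}\,\dd\zeta/\Phi(\cosh w)$. Let $k_w$ be the $m_w$-average of the heat kernels of $\Lapl$ at times $\zeta e^{-|w|}/2$.

The kernel of $X_0e^{-t\Delta}+e^{-t\Delta}X_0$ is obtained by applying $\partial_u-\partial_v$ to that of $e^{-t\Delta}$. This derivative annihilates $e^{u+v}$, so it only produces the factor $2\zeta^{-1}\sinh(v-u)$. Integration against $(\pi t)^{-1/2}\,\dd t$, justified by the positivity of $\psi_t$, yields \eqref{eq:Tkernel}.

Under $m_w$, the variable $\zeta^{-1}\cosh w$ has Laplace transform
\[
a\mapsto\Phi((1+a)\cosh w)/\Phi(\cosh w).
\]
This is continuous in $w$ and tends to $(1+a)^{-1}$ as $|w|\to\infty$, so the limit law is exponential. Hence the laws of $\zeta e^{-|w|}$, $|w|\ge1$, are tight in the open half-line $(0,\infty)$. Both properties of $k_w$ follow, since the heat kernel of $\Lapl$ is positive and continuous.
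\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endpoint}]
We shall fix a large $K\geq1$ and then let $A\to\infty$; constants do not depend on either. Put $\varepsilon=A^{-Q}$. Let $\Omega(\rho)$ be the $\rho$-neighbourhood of a maximal $A$-separated subset of $N$. For $1\le\rho\le A$, the set $\Omega(\rho)$ fills a proportion $\lesssim\rho^Q\varepsilon$ of any ball of radius at least $4A$, and $\Omega(1)$ fills a proportion $\simeq\varepsilon$.

Let $L=\lfloor c_0K^{-Q}/\varepsilon\rfloor$, with $c_0$ a small constant, and $R=4Ae^{8L}$. Let $f$ be the indicator function of
\[
\bigcup_{k=0}^{2L-1}\{x\in\dil_{e^{4k}}\Omega(1):|x|_N\le2R\}\times[4k,4k+1],
\]
and let
\[
U=\{|x|_N\le R\}\times\bigcup_{k=L}^{2L-1}[4k+2,4k+3].
\]
Then $|U|\simeq LR^Q$ and $\|f(\cdot,v)\|_1\lesssim\varepsilon R^Q$ for all $v$, so $\|f\|_1\lesssim\varepsilon|U|$. On $U$, formula \eqref{eq:Tkernel} applies and gives $Tf=T_+f-T_-f$, where $T_+f\ge0$ and $T_-f\geq0$ come from $v>u$ and $v<u$ respectively.

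If $(x,u)\in U$, $v\in[4k,4k+1]$ with $k\geq 0$, and $u-v\ge\log(4A)$, then the inner integral in \eqref{eq:Tkernel} is $\gtrsim\varepsilon$. As $\log\log A=o(\log L)$, there is $c_1>0$ such that, for all $A$ large enough in terms of $K$,
\[
T_-f\ge c_1\varepsilon\log L\qquad\text{on }U .
\]

Let $U'$ consist of the points $(x,u)\in U$ such that $x\notin\dil_{e^{4k}}\Omega(4K)$ for all $k=0,\dots,2L-1$. Then $|U\setminus U'|\lesssim LK^Q\varepsilon|U|$, so $|U\setminus U'|\le|U|/4$ if $c_0$ is small. On $U'$, only the points $y$ with $|y|_N>K$ contribute to $T_+f$. By Fubini's theorem,
\[
\int_{U'}T_+f\le C\,\eta(K)\,\varepsilon\log L\;|U| .
\]
Fix $K$ so that $C\eta(K)\le c_1/8$. By Chebyshev's inequality, $T_+f\le\frac12c_1\varepsilon\log L$ on a subset of $U'$ of measure at least $|U|/2$. On that subset $|Tf|\ge\frac12c_1\varepsilon\log L$. Hence $\|Tf\|_{L^{1,\infty}}\gtrsim\log L\,\|f\|_1$, and $L\to\infty$ as $A\to\infty$.
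\end{proof}

\section{Appendix: split groups}\label{S:app}

The facts in this section are variants of known results on the exponential radical \cite{Co,Gu2,Os}. We prove them in the form used above.

\subsection{Existence of a split cover}

\begin{prop}\label{prop:cover}
Every amenable connected Lie group $G$ is the image of a split group under a continuous homomorphism.
\end{prop}
\begin{proof}
By amenability, $\lie g=\lie r\rtimes\lie k$, where $\lie r$ is the radical and $\lie k$ is compact semisimple \cite{Pa}. The ideal $[\lie g,\lie r]$ is nilpotent and acts as zero on every finite-dimensional simple $\lie g$-module $V$ \cite[Chapter I, \S5]{Bo}. By Schur's lemma, $V$ is then a real or complex vector space on which $\lie r$ acts by scalars and $\lie k$ acts linearly. Choose a $\lie k$-invariant inner product on it, Hermitian in the complex case. Each $X\in\lie g$ then acts as $a_V(X)\,\mathrm{id}$ plus a skew-adjoint map, where $a_V$ is a real linear form vanishing on $[\lie g,\lie g]\supseteq\lie k$.

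Fix a composition series $(\lie g^k)$ of the adjoint representation. Choose $Z\in\lie r$ such that $a_V(Z)\ne0$ for each of its factors $V$ with $a_V\ne0$. Decompose $\lie g=\lie g_-\oplus\lie p\oplus\lie g_+$ according as the eigenvalues of $\ad Z$ have negative, zero or positive real part. Then $\lie p$ is a subalgebra containing $Z$, and $[\lie p,\lie g_\pm]\subseteq\lie g_\pm$. So the subalgebra $\lie e$ generated by $\lie g_+$ and $\lie g_-$ is an ideal. It is contained in $[\lie g,\lie r]$, because $\lie g_\pm=[Z,\lie g_\pm]$, and hence it is nilpotent.

The $\lie p$-module $(\lie p\cap\lie g^k)/(\lie p\cap\lie g^{k+1})$ embeds in $V=\lie g^k/\lie g^{k+1}$. If it is nonzero, then $a_V(Z)=0$, and so $a_V=0$. Thus all eigenvalues in the adjoint representation of $\lie p$ are purely imaginary. By \cite{Gu1}, the simply connected group $P$ with Lie algebra $\lie p$ has polynomial growth.

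Let $E$ be the simply connected group with Lie algebra $\lie e$. Addition is a surjective homomorphism $\lie e\rtimes\lie p\to\lie g$, which integrates to a surjection $E\rtimes P\to G$. Property \ref{S1} holds by construction. For \ref{S2}, take a composition series of the $\lie g$-module $\lie e$, and an inner product on $\lie e$ that induces on each factor the one chosen above. Since $\lie e\subseteq[\lie g,\lie r]$, it acts as zero on each factor.
\end{proof}

\subsection{Distance and moment estimates}

Let $G=E\rtimes P$ be split, and let $|\cdot|_P$ be the Carnot--Carath\'eodory norm on $P$ defined by the $X_j^P$. Recall that, on the simply connected nilpotent groups $E_i$,
\begin{equation}\label{eq:nilp}
|x|_{E_i}\le\|\log x\|\le C(1+|x|_{E_i})^C .
\end{equation}

\begin{lm}\label{lm:metric}
For $x\in E$ and $y\in P$, we have $1+|xy|\simeq\log(2+|x|_E)+|y|_P$.
\end{lm}
\begin{proof}
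Since $y$ is a product of $\lceil|y|_P\rceil$ elements of a fixed compact set, $|y|\lesssim1+|y|_P$. Let $(Y_k)$ be the union of bases of $\lie g_+$ and $\lie g_-$. By \ref{S1}, conjugation by one of the elements $\exp(\pm C\log(2+|t|)Z)$ brings $\exp(tY_k)$ into a fixed compact set. So $|\exp(tY_k)|\lesssim\log(2+|t|)$.

Every $x\in E$ is a product of a bounded number of factors $\exp(tY_k)$ with $|t|\lesssim1+\|\log x\|$. Indeed, this holds in a free nilpotent group on the generators $Y_k$, by Chow's theorem and dilation, and $E$ is a quotient of such a group. With \eqref{eq:nilp}, this proves the upper bound for $|xy|$.

Conversely, let $g_j=x_jy_j$ and $g_1\cdots g_k=xy$. Then $y=y_1\cdots y_k$, and $x$ is the product of the conjugates of $x_j$ by $y_1\cdots y_{j-1}$. As $\|\Ad(y)\|\le Ce^{C|y|_P}$, it follows that
\begin{equation}\label{eq:product}
|x|_E\le C\sum_{j=1}^k e^{C|y_1\cdots y_{j-1}|_P}\,|x_j|_E .
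\end{equation}
The lower bound follows on writing $xy$ as a product of $\lceil|xy|\rceil$ elements of the closed unit ball.
\end{proof}

\begin{lm}\label{lm:scale}
For $s\ge1$, the measures $h_{s^2}$, $h_{s^2}^P$, $J_s$, $S_s^i$ and $Q_s^i$ have scale $s$.
\end{lm}
\begin{proof}
For $h^P_{s^2}$ this follows from \eqref{eq:polyheat} on $P$ and Lemma \ref{lm:metric}. For $S_s^i$, and hence for $Q^i_s$, use \eqref{eq:polyheat} on $E_i$ and the bound $|x|\lesssim s+\log(2+e^{-s}|x|_{E_i})$.

Let $g_j=x_jy_j$ be independent with law $h$, so that the $y_j$ have law $h_1^P$. By Lemma \ref{lm:metric} and \eqref{eq:product},
\[
|g_1\cdots g_k|\lesssim\log(2+k)+\max_{j\le k}|g_j|+\max_{j\le k}|y_1\cdots y_j|_P .
\]
Let $M>2$. By \eqref{eq:localheat}, the first maximum has $L^M$-norm $\lesssim k^{1/M}$. For the second, split $y_1\cdots y_j$ into dyadic blocks of distinct lengths. There are at most $k2^{-b}$ dyadic blocks of length $2^b$, so by \eqref{eq:polyheat} the $L^M$-norm of this maximum is
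\[
\lesssim\sum_{1\le 2^b\le k}(k2^{-b})^{1/M}\,2^{b/2}\lesssim\sqrt k .
\]
Thus $h_k$ has scale $\sqrt k$ for integers $k\ge1$. Noninteger times are covered by \eqref{eq:localheat}, and the claim for $J_s$ follows by summing the series \eqref{eq:J}.
\end{proof}

\end{document}
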